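# The volume spectrum has multiplicity at most dim M + 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g)$ be a closed Riemannian manifold of dimension $3\le d\le 7$. We prove that at most $d+1$ terms of its volume spectrum can coincide. The bound is sharp, and holds for every metric and at every level of the spectrum. When it is attained, every tangent hyperplane at a generic point is tangent to a min-max minimal hypersurface. On a four-manifold with odd Euler characteristic or nonzero signature, the volume spectrum of every metric is simple. We also show that the first $d+1$ widths coincide on $\mathbb{RP}^3$, $\mathbb{CP}^3$ and $\mathbb{RP}^7$, so this property does not characterize spheres.

## 1. Introduction

Throughout, $(M,g)$ is a closed connected smooth Riemannian manifold of dimension $d=n+1$, with $3\le d\le7$. Its volume spectrum is the sequence of min-max widths $\omega_1\le\omega_2\le\cdots$. Each width is the mass of a *minimal cycle*, that is, a varifold $\sum m_i|\Sigma_i|$ where the $m_i$ are positive integers and the $\Sigma_i$ are disjoint connected closed embedded minimal hypersurfaces. The *multiplicity of a width* $\omega$ is the number of indices $p$ with $\omega_p=\omega$. It should not be confused with the integers $m_i$.

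### Previous results

Marques and Neves [MN1] showed that $\omega_p=\omega_{p+1}$ forces infinitely many minimal hypersurfaces. For analytic metrics of positive Ricci curvature, Aiex [Ai] bounded the multiplicity of a width by the category of a set of minimal hypersurfaces. To my knowledge, no bound independent of $p$, or of $g$, was known.

The nearest analogies suggest that no such bound exists. On the round two-sphere the width $2\pi k$ has multiplicity $2k+1$ [CM]. In dimension at least three, the first nonzero Laplace eigenvalue can have any multiplicity [CdV].

Coincidences among widths are tied to Zoll geometry. Ambrozio, Marques and Neves [AMN] proved that a surface with $\omega_1=\omega_3$ is a Zoll sphere or a projective plane. Martins [Ma] proved that a surface with $\omega_1=\omega_4$ is a round projective plane. The known three-dimensional analogues concern widths defined with spheres or projective planes only [AMN, Ma, Wa].

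For the volume spectrum itself, Martins proposed that $\omega_1=\omega_{d+1}$ should yield a Zoll-like $d$-sweepout by minimal hypersurfaces. He also suggested that the sphere might be the only manifold of dimension $d\ge3$ on which this equality can hold.

### New results

**Theorem A.** *For every metric $g$ and every $p\ge1$,*
$$\omega_p(M,g)<\omega_{p+d+1}(M,g).$$

This is sharp, since $\omega_1=\omega_{d+1}$ on the round sphere. On the round $S^3$ it is attained a second time, by $\omega_5=\dots=\omega_8$ (Nurser and Marques; see [CL]).

The next theorem, with $k=d$, describes the equality case and confirms Martins's proposal. Here $\lambda$ is the cohomology class that defines the widths, recalled in §2.

**Theorem B.** *Suppose $\omega_p=\omega_{p+k}$ with $1\le k\le d$. Then there is a compact connected set $K_0$ of minimal cycles of mass $\omega_p$, on which $\lambda^k\neq0$ in Čech cohomology, with the following properties.*

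1. *For every $x$ in an open dense set $G\subset M$ and every $(k-1)$-dimensional subspace $E\subset T_xM$, some $V\in K_0$ satisfies $x\in\operatorname{spt}V$ and $E\subset T_x\operatorname{spt}V$.*
2. *If $d\le4$ or $\mathrm{Ric}>0$, one can take $G=M$. If in addition $k\geq2$, then $K_0=\{m|\Sigma|\}$, where $m$ is a fixed odd integer and $\Sigma$ ranges over a smoothly compact family of connected separating hypersurfaces. When $p=1$, this integer is $m=1$.*

Topology lowers the bound in Theorem A.

**Theorem C.** *Suppose $d\le4$ or $\mathrm{Ric}>0$. If the Stiefel–Whitney class $w_j(M)$ is nonzero, every width has multiplicity at most $d+1-j$.*

*If $d=4$ and $M$ has odd Euler characteristic, or is orientable with nonzero signature, then $\omega_1<\omega_2<\omega_3<\cdots$ for every metric.*

Thus every metric on $\mathbb{CP}^2$, $\mathbb{RP}^4$ or the K3 surface has simple volume spectrum, however symmetric it is.

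Martins's second suggestion turns out to be false.

**Theorem D.** *For the round $\mathbb{RP}^3$ and $\mathbb{RP}^7$, and for the Fubini–Study $\mathbb{CP}^3$ with curvature in $[1,4]$,*
$$\omega_1=\dots=\omega_{d+1}<\omega_{d+2}.$$
*The common values are $\pi^2$, $\pi^4/4$ and $\pi^3/4$, respectively.*

Batista and Lima had computed the first three widths of $\mathbb{RP}^3$ and the first two of $\mathbb{RP}^7$ [BL1, BL2]. Ramírez-Luna [RL] had shown $\omega_1(\mathbb{CP}^3)\le\pi^3/4$. By [Ma, Theorem A], $\mathbb{CP}^3$ carries no Zoll family of embedded hypersurfaces. So Theorem B cannot be strengthened to produce such a family.

If $\mathrm{Ric}>0$, each $\omega_p$ is the area of a connected embedded minimal hypersurface [Zh]. Theorem A and the Weyl law $\omega_p\sim c\,p^{1/d}$ [LMN] therefore give a counting result with no genericity assumption.

**Corollary E.** *If $\mathrm{Ric}>0$, there is $c>0$ such that, for large $L$, the areas of connected closed embedded minimal hypersurfaces take at least $cL^d$ distinct values in $[0,L]$.*

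### The idea

A separating hypersurface has a defining function $f$ whose 1-jet never vanishes, and exchanging the two sides changes the sign of $f$. Evaluating the jet at one point gives an odd map to $\mathbb R^{d+1}\setminus\{0\}$. This forces $\lambda^{d+1}=0$ on any smoothly compact family. It is a nonlinear version of Cheng's multiplicity argument [Ch].

The critical set of min-max theory need not be smoothly compact, since sheets can merge and necks can pinch. A parity property (§3) lets us handle merging sheets. In §4 we show that necks pinch only over a nowhere dense set.

## 2. Notation and quoted results

Let $\mathcal Z$ be the space of mod 2 flat $n$-boundaries of finite mass, with the flat topology. Write $\mathbf M(T)$ for the mass of $T$ and $|T|$ for its varifold. Cohomology is Čech cohomology with $\mathbb Z_2$ coefficients.

Give $BV(M;\{\pm1\})$ the $L^1$ topology. The map $u\mapsto\partial\{u=1\}$ is a double cover of $\mathcal Z$, with deck transformation $u\mapsto-u$ [MN2, §5]. We write $\lambda$ for the class of this cover and for its pullbacks.

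A *$p$-sweepout* is a map $\Phi$ from a finite simplicial complex to $\mathcal Z$, continuous in the flat and varifold topologies, with $\Phi^*\lambda^p\ne0$. The width $\omega_p$ is the infimum of $\max\mathbf M\circ\Phi$ over $p$-sweepouts.

An *$(\varepsilon,\delta)$-deformation* of $T$ in an open set $U$ is a sequence $T=T_0,\dots,T_q$ in $\mathcal Z$ satisfying
$$\operatorname{spt}(T_i-T)\subset U,\qquad \mathbf M(T_i-T_{i-1})\le\delta,\qquad \mathbf M(T_i)\le\mathbf M(T)+\delta,\tag{1}$$
and $\mathbf M(T_q)<\mathbf M(T)-\varepsilon$. Let $\mathfrak a(U,\varepsilon)$ be the set of $T$ which, for some $\delta>0$, have no such deformation. A varifold is *almost minimizing in $U$* if, for every $\varepsilon>0$, it is a limit of varifolds $|T|$ with $T\in\mathfrak a(U,\varepsilon)$.

We use the following results.

**(F1)** For each $q$ there are mass-continuous $q$-sweepouts $\Phi_i$ with $\max\mathbf M\circ\Phi_i\to\omega_q$, such that every subsequential limit of varifolds $|\Phi_i(x_i)|$ that has mass $\omega_q$ is stationary. This is the pull-tight procedure followed by approximation [MN2, §2 and Proposition 3.7].

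**(F2)** There is $C_0$ such that any $S,T\in\mathcal Z$ with $\mathbf M(S-T)$ small are joined by a mass-continuous path staying within mass distance $C_0\mathbf M(S-T)$ of $S$ [MN1, Theorem 3.10].

**(F3)** Given a small closed ball $B\subset U$, $T\in\mathcal Z$ and $L,\delta>0$, there is $\eta>0$ with the following property. Suppose $S,S'\in\mathcal Z$ agree with $T$ outside $B$, have mass at most $L$, and are at flat distance less than $\eta$. Then they are joined by a finite sequence $S_i\in\mathcal Z$ with $\operatorname{spt}(S_i-T)\subset U$, $\mathbf M(S_i-S_{i-1})\le\delta$ and $\mathbf M(S_i)\le L+\delta$ [Pi, Lemma 3.8; ZZ, Lemma A.1].

**(F4)** A varifold that is almost minimizing in $U$ is stationary and stable in $U$ [Pi, 3.3]. Suppose $V\neq0$ is stationary, and each $x$ has an $r>0$ such that $V$ is almost minimizing in every annulus $A(x,s,r)$, $0<s<r$. Then $V$ is a minimal cycle [Pi; SS; MN1, Theorem 2.11].

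**(F5)** Stable properly embedded minimal hypersurfaces of bounded area in an open subset of $M$ satisfy interior curvature bounds [SS].

We also use the monotonicity formula, the constancy theorem and Allard's theorem. The Jacobi operator of $\Sigma$ is $J_\Sigma=\Delta+|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)$.

## 3. A compact critical set that carries the topology

Fix $p$, and put $\omega=\omega_p$ and $N=3^{2p+1}$. An *$N$-system* is a list of $N$ concentric open geodesic annuli $A(x,s_i,r_i)$ with $0<s_i<r_i<\operatorname{inj}M$ and $4r_{i+1}<s_i$.

Let $P$ be the compact metrizable space of pairs $(V,T)$, where $V$ is an $n$-varifold, $T\in\mathcal Z$, and both have mass at most $\omega+1$. Pull $\lambda$ back to $P$ through $T$. We identify a cycle $T$ with the pair $(|T|,T)$.

Call a pair almost minimizing in $U$ if it lies in the closure of $\mathfrak a(U,\varepsilon)\cap P$ for every $\varepsilon>0$. Let $K$ be the set of $(V,T)\in P$ such that

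- $V$ is stationary and has mass $\omega$;
- $(V,T)$ is almost minimizing in at least one annulus of every $N$-system.

These conditions are closed, so $K$ is compact. For varifolds, the second condition comes from Pitts's work; see also [CL, §3]. The parity statement below is close to [MN2, Proposition 4.10].

**Lemma 3.1.** *If $(V,T)\in K$, then $V=\sum m_i|\Sigma_i|$ is a minimal cycle and $T=\sum m_i\Sigma_i \pmod 2$.*

*Proof.* If the annulus condition of (F4) failed at $x$, we could successively choose an $N$-system centered at $x$ in none of whose annuli $V$ is almost minimizing. So $V$ is a minimal cycle. Since $\operatorname{spt}T\subset\operatorname{spt}V$, the constancy theorem shows that $T$ is a sum of some of the $\Sigma_i$.

Fix a component $\Sigma$, of multiplicity $m$. The pair is almost minimizing in some annulus $U$ containing a point $x\in\Sigma$. On a small disc about $x$ in $\Sigma$, choose $\phi>0$ with $J_\Sigma\phi<0$. The normal graphs of $t\phi$ foliate a neighborhood $W$ of $x$ that meets no other component. For $t\neq0$ their mean curvature vectors point strictly towards $\Sigma$. Let $B\subset W\cap U$ be a small closed ball centered at $x$.

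Take $T_j\to(V,T)$ with no $(\varepsilon_j,\delta_j)$-deformation in $U$, where $\varepsilon_j\to0$. Let $\eta_j$ be given by (F3) for $T_j$, $L=\mathbf M(T_j)$ and $\delta_j$. The cycles of mass at most $\mathbf M(T_j)$ that agree with $T_j$ outside $B$ form a flat-compact set. Those reachable from $T_j$ within this set, by finitely many steps of flat length less than $\eta_j$, form a closed subset. Let $S_j$ minimize mass in that subset.

By (F3), $T_j$ is joined to $S_j$ by a sequence satisfying (1) with $\delta=\delta_j$. Hence $\mathbf M(S_j)\ge\mathbf M(T_j)-\varepsilon_j$, and concatenating sequences shows $S_j\in\mathfrak a(U,\varepsilon_j)$. Moreover, no flat-small modification inside $B$ lowers the mass of $S_j$. So in the interior of $B$, the cycle $S_j$ is stable and locally area minimizing, hence smooth and embedded.

Pass to a limit $(V^*,T^*)$ of the $S_j$. It agrees with $(V,T)$ outside $B$ and is almost minimizing in $U$, so $V^*$ is stationary. The maximum principle [Wh], applied where $|t|$ is largest on $\operatorname{spt}V^*\cap B$, gives $\operatorname{spt}V^*\cap B\subset\Sigma$. By constancy, $(V^*,T^*)=(V,T)$.

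By (F5), near $x$ the cycle $S_j$ consists of exactly $m$ graphs converging to $\Sigma$. So the coefficient of $\Sigma$ in $T$ is $m$ mod 2. ∎

We may therefore regard $K$ as a compact set of minimal cycles. Its double cover $\widetilde K$ consists of the pairs $(V,u)$, where $u=\pm1$ changes sign exactly across the components of odd multiplicity.

The next proof combines the Lusternik–Schnirelmann argument of [MN1] with a continuous form of Pitts's combinatorial argument.

**Proposition 3.2.** *If $\omega_p=\omega_{p+k}$ with $k\geq1$, then $\lambda^k\ne0$ on some connected component $K_0$ of $K$.*

*Proof.* Suppose not. By continuity of Čech cohomology, $\lambda^k$ vanishes on an open and closed neighborhood in $K$ of each component. It therefore vanishes on $K$, and then on an open neighborhood $O$ of $K$ in $P$. Choose an open $O'\supset K$ with $\overline{O'}\subset O$.

Let $\Phi_i:X_i\to\mathcal Z$ be the $(p+k)$-sweepouts of (F1). After subdivision, $X_i$ is the union of subcomplexes $Y_i,Z_i$ with $\Phi_i(Z_i)\subset O$ and $\Phi_i(Y_i)\cap O'=\emptyset$. Since $\lambda^k=0$ on $Z_i$ and $\lambda^{p+k}\neq0$ on $X_i$, we have $\lambda^p\ne0$ on $Y_i$. This remains true when we replace $Y_i$ by its $p$-skeleton, which we do.

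Consider the subsequential limits in $P$ of points $\Phi_i(y_i)$, $y_i\in Y_i$, whose varifold has mass $\omega$. They form a compact set of stationary pairs disjoint from $K$. Each has a neighborhood, an $N$-system and an $\varepsilon>0$ such that the neighborhood misses $\mathfrak a(A,\varepsilon)$ for every annulus $A$ of the system. By compactness we can fix $\varepsilon>0$ and a large $i$ so that $\Phi=\Phi_i$ and $Y=Y_i$ satisfy:

- $\mathbf M\circ\Phi\le\omega+\varepsilon/2$;
- each $y$ in $Y'=\{y\in Y:\mathbf M(\Phi(y))\ge\omega-\varepsilon\}$ has an $N$-system such that, for every $\delta>0$, $\Phi(y)$ has an $(\varepsilon,\delta)$-deformation in each of its annuli.

Fix a small $\delta$ with $N(C_0+3)\delta<\varepsilon/4$. Embed $Y$ in $\mathbb R^{2p+1}$. Let $Q_\alpha$ be the closed cubes of a fine lattice that meet $Y'$, and let $Q'_\alpha$ be the concentric open cubes of twice the side. Take the lattice so fine that $\Phi(Y\cap Q_\alpha')$ has mass diameter less than $\delta$. Each $Q'_\alpha$ meets at most $N-1$ others, which we call its neighbors. Pick $y_\alpha\in Q_\alpha\cap Y'$, together with its $N$-system, and put $T_\alpha=\Phi(y_\alpha)$.

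We select an annulus $A_\alpha$ from each system so that neighbors receive disjoint annuli. At each step, take an annulus of least outer radius $r$ among those remaining in the unassigned systems. Assign it to its owner, and delete the annuli that meet it from the systems of the unassigned neighbors. Its diameter is at most $2r$, whereas any two remaining annuli of one unassigned system are more than $3r$ apart. So each neighbor loses at most one annulus, and no system is exhausted.

Apply (F2) to an $(\varepsilon,\delta)$-deformation $(T_{\alpha,l})_{l=0}^{q}$ of $T_\alpha$ in $A_\alpha$. This gives a mass-continuous path $D_\alpha:[0,1]\to\mathcal Z$ from $0$ to $T_{\alpha,q}-T_\alpha$, each value of which is within $C_0\delta$ of some $T_{\alpha,l}-T_\alpha$. Choose continuous functions $\eta_\alpha$ with values in $[0,1]$, supported in $Q'_\alpha$ and equal to $1$ on $Q_\alpha$. Set
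$$\Phi'(y)=\Phi(y)+\sum_\alpha D_\alpha(\eta_\alpha(y)).$$
Scaling the $\eta_\alpha$ gives a homotopy to $\Phi$, so $\Phi'$ is a $p$-sweepout.

At a given $y$, at most $N$ terms are active, and their annuli are disjoint. Replace each by a nearby $E_\alpha=T_{\alpha,l}-T_\alpha$, taking $l=q$ when $\eta_\alpha(y)=1$. The total error in mass is at most $NC_0\delta$. By disjointness,
$$
\begin{aligned}
\mathbf M\Big(\Phi(y)+\sum E_\alpha\Big)-\mathbf M(\Phi(y))&=\sum\big[\mathbf M(\Phi(y)+E_\alpha)-\mathbf M(\Phi(y))\big]\\
&\le\sum\big[\mathbf M(T_\alpha+E_\alpha)-\mathbf M(T_\alpha)+2\delta\big].
\end{aligned}
$$
Each term of the last sum is at most $3\delta$. If $y\in Y'$, one of them is at most $2\delta-\varepsilon$. Hence $\mathbf M\circ\Phi'\le\omega-\varepsilon/4$ on all of $Y$, contradicting $\omega=\omega_p$. ∎

## 4. Curvature bounds on the critical set

Let $\mathcal G$ be the set of connected components of supports of elements of $K$, with the Hausdorff metric. By monotonicity, their areas are at least some $a_0>0$. By monotonicity and constancy, every sequence in $\mathcal G$ has a subsequence with $\Gamma_j\to\Sigma\in\mathcal G$ and $|\Gamma_j|\to m|\Sigma|$ for an integer $m\ge1$.

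Call a connected closed embedded minimal hypersurface *doubly stable* if its two-sided cover is stable. For a two-sided hypersurface this just means stable. If $\mathrm{Ric}>0$, there are none.

**Lemma 4.1.** *Suppose $\Gamma_j\in\mathcal G$ and $|\Gamma_j|\to m|\Sigma|$. If $m=1$, the convergence is smooth. If $m\ge2$, then $\Sigma$ is doubly stable.*

*Proof.* The first statement is Allard's theorem. For the second, pass to a subsequence such that, on each ball of a countable base, $\sup|\mathrm{II}_{\Gamma_j}|$ either stays bounded or tends to infinity. Let $Z$ be the set of points that lie in no ball of the first kind.

If $Z$ were infinite, there would be an $N$-system, centered at an accumulation point, all of whose annuli meet $Z$. Infinitely many $\Gamma_j$ are stable in one of these annuli, contradicting (F5). So $Z$ is finite.

We conclude as in [Sh]. Over compact subsets of the two-sided cover of $\Sigma\setminus Z$, the hypersurface $\Gamma_j$ is given by $m$ ordered graphs. By Harnack's inequality, the normalized difference of the top and bottom graphs subconverges to a positive Jacobi field. This gives stability away from $Z$. Finite sets have zero capacity because $n\ge2$, so $\Sigma$ is doubly stable. ∎

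### The foliation near a doubly stable hypersurface

The following construction is standard; compare [So]. Let $\Sigma$ be doubly stable. If it is one-sided, we work in the double cover of a tubular neighborhood and replace each nearby hypersurface by a component of its preimage. Lemma 4.1 holds for these lifts, with the same proof. A condition on a hypersurface is then required of at least one of its lifts.

Let $\varphi>0$ be the first eigenfunction of $J_\Sigma$. Then $J_\Sigma$ is invertible on $\varphi^\perp$. The implicit function theorem gives unique small functions $w_t\perp\varphi$, with $w_t=O(t^2)$, such that the graph $\Sigma_t$ of $t\varphi+w_t$ has mean curvature
$$H=c(t)\varphi .$$
Here $c$ is smooth, $c(0)=0$, and $H$ is the divergence of the unit normal pointing towards increasing $t$.

For small $\tau$, the leaves $\Sigma_t$ with $|t|<2\tau$ foliate a neighborhood of $\Sigma$. We regard $t$ as a function there, and write $a(\Gamma)=\min_\Gamma t$ and $b(\Gamma)=\max_\Gamma t$. The following facts hold in $\{|t|\le\tau\}$.

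**(a)** A minimal hypersurface that is a sufficiently small smooth graph over a leaf is itself a leaf. This is the uniqueness in the implicit function theorem.

**(b)** If a connected closed minimal hypersurface $\Gamma$ is not a leaf, then $c(a(\Gamma))>0>c(b(\Gamma))$. This is the strong maximum principle.

**(c)** If $\Sigma_s$ is minimal and stable, then $c'(s)\ge0$. Indeed, the normal speed $v>0$ of the leaves satisfies $-J_{\Sigma_s}v=c'(s)\varphi$.

**Proposition 4.2.** *Let $G$ be the set of points having a neighborhood in which the elements of $\mathcal G$ have uniformly bounded curvature. Then $G$ is open and dense.*

*Proof.* Openness is clear. Let $\mathcal S\subset\mathcal G$ be the set of limits of sequences in $\mathcal G$ with $\max|\mathrm{II}|\to\infty$. Its members cover $M\setminus G$. They are doubly stable by Lemma 4.1, so by (F5) their own curvature is uniformly bounded.

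Fix $\Sigma\in\mathcal S$ and its foliation. A nearby $\Sigma'\in\mathcal S$ is a union of small ordered graphs over $\Sigma$, and is a single graph because it is connected. By (a), $\Sigma'=\Sigma_s$ with $c(s)=0$.

If $c$ vanished near $s$, then (b) would make every element of $\mathcal G$ near $\Sigma'$ a leaf. Leaves have bounded curvature, so this contradicts $\Sigma'\in\mathcal S$. Thus $s$ lies in the boundary of the closed set $\{c=0\}$, which is nowhere dense.

So the members of $\mathcal S$ near $\Sigma$ lie in one closed nowhere dense subset of $M$. Countably many such neighborhoods cover the separable metric space $\mathcal S$. Baire's theorem finishes the proof. ∎

Proposition 4.2 suffices for Theorems A and B(1). The other statements need a global bound.

**Proposition 4.3.** *Suppose $d\le4$ or $\mathrm{Ric}>0$. Then the supports of the elements of a connected component $K_0$ of $K$ have uniformly bounded curvature.*

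*Proof.* If $\mathrm{Ric}>0$, this follows from Lemma 4.1. So assume $n\le3$.

**Step 1.** *Consider the foliation near a doubly stable hypersurface. Suppose $|s|\le\tau$, with $c>0$ immediately to the left of $s$ and $c<0$ immediately to the right. Then no sequence $\Gamma_j\in\mathcal G$ with $a(\Gamma_j)<s<b(\Gamma_j)$ converges to $\Sigma_s$.*

Suppose one does. The $\Gamma_j$ are not leaves, so $\Sigma_s$ is stable by (a) and Lemma 4.1. By (c) and the sign change, $c(s)=c'(s)=c''(s)=0$.

Translate $t$ so that $s=0$. Write $\Gamma=\Gamma_j$ and $h=b(\Gamma)-a(\Gamma)$, so $h\to0$. Along $\Gamma$ we have $|t|\le h$, and the mean curvature $H$ of the leaves is $O(h^3)$. Let $\theta\geq0$ be the sine of the angle between $\Gamma$ and the leaves.

The flow of $\xi=\nabla t/|\nabla t|^2$ preserves the foliation and its normal direction. That direction is therefore an eigendirection of $\mathcal L_\xi g$, and so $\operatorname{div}_\Gamma\xi=|\xi|H+O(\theta^2)$. Minimality gives
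$$0=\int_\Gamma\operatorname{div}_\Gamma(t\xi)=\int_\Gamma\big(\theta^2+t|\xi|H+O(h\theta^2)\big),$$
and hence
$$\int_\Gamma\theta^2\le Ch^4.\tag{2}$$

Fix an integer $R$ and put $\delta=h/(2R)$. For $z\in\Gamma$ let $\psi=\beta((t-t(z))/\delta)$. Here $\beta$ is a fixed cutoff with values in $[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. We have $|\nabla^\Gamma t|\le C\theta$ and $|\Delta_\Gamma t|\le C(|H|+\theta)$, so
$$|\Delta_\Gamma\psi|\le C(\delta^{-2}\theta^2+\delta^{-1}\theta+\delta^{-1}h^3).$$
By (2), Cauchy–Schwarz and the bound $\operatorname{area}(\Gamma\cap B_\rho(z))\le C\rho^n$,
$$\int_{\Gamma\cap B_\rho(z)}|\Delta_\Gamma\psi|\le C_R(h^2+h\rho^{n/2}).$$

For $\rho\le\rho_0(M)$, the mean value inequality on minimal hypersurfaces reads
$$\frac d{d\rho}\Big(e^{C\rho}\rho^{-n}\int_{\Gamma\cap B_\rho(z)}\psi\Big)\ge-C\rho^{1-n}\int_{\Gamma\cap B_\rho(z)}|\Delta_\Gamma\psi|.$$
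There is a fixed $\kappa>0$ with $\psi=1$ on $B_{\kappa\delta}(z)$. Integrate from $\kappa\delta$ to $\rho_0$. Since $n\le3$, the right side contributes at most $C_Rh$ in absolute value. By monotonicity, the initial value is bounded below by a positive constant. So for large $j$ we have $\int_\Gamma\psi\ge c_1$, with $c_1>0$ independent of $R$ and $z$.

Since $\Gamma$ is connected, we can choose $R$ points $z$ whose values $t(z)$ are $2\delta$ apart. The corresponding functions $\psi$ have disjoint supports, so $\operatorname{area}\Gamma\ge Rc_1$. For large $R$ this contradicts the area bound.

**Step 2.** *The set $\mathcal G_0$ of components of supports of elements of $K_0$ has finitely many connected components.*

Consider the compact space of pairs $(V,\Gamma)$, where $V\in K_0$ and $\Gamma$ is a component of $\operatorname{spt}V$. Its projection to $K_0$ is open, because every component of a limit is a limit of components. So every nonempty open and closed subset projects onto $K_0$. The fibers have at most $\omega/a_0$ points. Hence this space, and its image $\mathcal G_0$, have finitely many components.

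**Step 3.** Suppose the curvature is unbounded. By Step 2, some connected component $\mathcal C$ of $\mathcal G_0$ contains a sequence $\Gamma_j\to\Sigma\in\mathcal C$ with $\max|\mathrm{II}_{\Gamma_j}|\to\infty$. Then $\Sigma$ is doubly stable, and for large $j$ the $\Gamma_j$ are not leaves of its foliation.

By (b), $a(\Gamma_j)$ lies in a component $I_j$ of $\{c>0\}$, and $b(\Gamma_j)$ lies in a component $I'_j$ of $\{c<0\}$ to the right of $I_j$. The set
$$\{\Gamma\in\mathcal C:\ \Gamma\subset\{|t|<\tau\},\ a(\Gamma)\in I_j,\ b(\Gamma)\in I'_j\}$$
is open in $\mathcal C$, is nonempty, and omits $\Sigma$. So it has a boundary point $\Gamma'_j$.

By Step 1, $\Gamma'_j$ is not a leaf. By (b), it still satisfies $a(\Gamma'_j)\in I_j$ and $b(\Gamma'_j)\in I'_j$. It must therefore touch $\{|t|=\tau\}$. Passing to a subsequence and using the symmetry $t\mapsto-t$, we may assume $a(\Gamma'_j)=-\tau$.

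Now $I_j$ is independent of $j$. Its right endpoint is $0$, since $a(\Gamma_j)\to0$ and $c(0)=0$. If $I'_j$ were constant along a subsequence, its left endpoint would be $0$, and the $\Gamma_j$ would contradict Step 1. So we may assume the $I'_j$ are distinct, and hence shrink to $0$. A limit of the $\Gamma'_j$ then has $a=-\tau$ and $b=0$. This contradicts (b), because $c(0)=0$. ∎

## 5. Proofs of Theorems A, B and C

The next lemma spreads merging sheets apart in a continuous way. It is a variant of the Pontryagin–Thom construction, and it is where parity is used.

**Lemma 5.1.** *Let $K'\subset K$ be compact, and let $U'\Subset U\subset M$ be open; we allow $U'=U=M$. Suppose the supports of the elements of $K'$ have uniformly bounded curvature in $U$. For all small $r>0$ there are smooth functions $f_{V,u}$ on $U'$, depending continuously in $C^1_{\rm loc}$ on $(V,u)\in\widetilde K'$, such that:*

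1. *$f_{V,-u}=-f_{V,u}$.*
2. *If $f_{V,u}(y)=0$, then $df_{V,u}(y)\neq0$. Moreover, the kernel of $df_{V,u}(y)$ is $o(1)$-close to the tangent plane of $\operatorname{spt}V$ at a point within distance $r$ of $y$. Here $o(1)\to0$ uniformly as $r\to0$.*

*Proof.* Fix $\rho$ small relative to the curvature bound, the geometry of $M$ and $\operatorname{dist}(U',M\setminus U)$. Take $r\ll\rho$.

For $x\in U'$, let $D_1,\dots,D_l$ be the components of $\operatorname{spt}V\cap B_\rho(x)$ that meet $B_{2r}(x)$, each repeated according to its multiplicity. They are graphical discs of definite size and bounded curvature, and distinct ones are disjoint. Their tangent planes in $B_{4r}(x)$ therefore differ by $o(1)$, since otherwise they would cross. Coorient them consistently, and let $h_i$ be the signed distance to $D_i$. By Lemma 3.1, there is a constant $\sigma=\pm1$ with
$$u=\sigma\,(-1)^{\#\{i\,:\,h_i>0\}}\quad\text{a.e. in }B_r(x).$$

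Choose a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,-1]$, $\zeta'>0$ on $(-1,1)$, and $\zeta(-s)=1-\zeta(s)$. On $B_r(x)$ put
$$f_{V,u}=\sigma\cos\Big(\pi\sum_i\zeta(h_i/r)\Big).$$

Reversing all the coorientations multiplies both $\sigma$ and the cosine by $(-1)^l$. A sheet with $h_i(y)\ge r$ contributes a factor $-1$ to both formulas at $y$, and a sheet with $h_i(y)\le-r$ contributes nothing. So the value at $y$ depends only on $u$ near $y$ and on the sheets that meet $B_r(y)$. Thus $f_{V,u}$ is well defined on $U'$, and it is odd in $u$.

Let $(V_j,u_j)\to(V,u)$. The number of sheets is bounded, and they subconverge smoothly. The number converging to a given sheet of $V$, counted with repetition, is its multiplicity. The signs $\sigma$ converge because $u_j\to u$. This proves continuity.

If $f_{V,u}(y)=0$, the sum $\sum\zeta(h_i(y)/r)$ is not an integer. So $|h_i(y)|<r$ for some $i$, and at $y$
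$$df_{V,u}=\pm\frac\pi r\sum_i\zeta'(h_i/r)\,dh_i .$$
The coefficients $\zeta'(h_i/r)$ are nonnegative and not all zero, and the $dh_i$ are unit covectors that agree up to $o(1)$. This proves the second property. ∎

We use the following form of the Borsuk–Ulam theorem. An odd map $\widetilde K'\to\mathbb R^k\setminus\{0\}$ induces a map $K'\to\mathbb{RP}^{k-1}$ that pulls the generator back to $\lambda$. It therefore forces $\lambda^k=0$ on $K'$.

**Proof of Theorem A.** Choose a point $x$ in the set $G$ of Proposition 4.2, and apply Lemma 5.1 to $K$ near $x$. The map
$$(V,u)\longmapsto\big(f_{V,u}(x),\,df_{V,u}(x)\big)\in\mathbb R^{d+1}$$
is continuous, odd and nowhere zero. So $\lambda^{d+1}=0$ on $K$. By Proposition 3.2, $\omega_p\ne\omega_{p+d+1}$. ∎

**Proof of Theorem B.** Take $K_0$ from Proposition 3.2 and $x\in G$. The odd map
$$(V,u)\longmapsto\big(f_{V,u}(x),\,df_{V,u}(x)|_E\big)\in\mathbb R^k$$
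must vanish somewhere on $\widetilde K_0$. By Lemma 5.1, some $V_r\in K_0$ passes within distance $r$ of $x$, with a tangent plane containing $E$ up to an error $o(1)$. Let $r\to0$. Compactness and the curvature bound near $x$ give statement 1.

If $d\le4$ or $\mathrm{Ric}>0$, Proposition 4.3 makes this argument valid at every $x$. Assume this, and assume $k\ge2$.

Let $S$ be any doubly stable hypersurface. Say that $V$ *avoids* $S$ if each component of $\operatorname{spt}V$ equals $S$ or is disjoint from it. This condition is closed in $K_0$, by the curvature bound and the maximum principle. It is also open, because components close to $S$ are leaves of its foliation, by the curvature bound and (a). By statement 1, some element of $K_0$ is tangent to a normal line of $S$, and so does not avoid $S$. Since $K_0$ is connected, no element of $K_0$ avoids $S$.

Suppose $V\in K_0$. By the preceding paragraph, no component of $\operatorname{spt}V$ is doubly stable. If $\operatorname{spt}V$ were disconnected, the metric completion of some component of its complement would have at least two boundary components, all unstable. Pushing them inwards by their first eigenfunctions gives a strictly mean convex domain. Minimizing area among boundaries that separate one boundary component from the others gives a two-sided stable minimal hypersurface disjoint from $\operatorname{spt}V$. Then $V$ avoids its components, which is impossible.

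Hence $V=m|\Sigma|$ with $\Sigma$ connected and not doubly stable. By Lemma 4.1, these $\Sigma$ form a smoothly compact family and $m$ is constant on $K_0$. If $m$ were even, then $T=0$ throughout $K_0$, and $\lambda$ would vanish there. So $m$ is odd, and $\Sigma=T$ is a boundary.

Since $\lambda\neq0$ on the connected set $K_0$, the cover $\widetilde K_0$ is connected. So $(V,u)$ is joined to $(V,-u)$ by finite chains in which consecutive hypersurfaces are arbitrarily close in the smooth topology. Interpolating by graphs gives 1-sweepouts of mass at most $\omega_p/m+o(1)$. Thus $\omega_1\le\omega_p/m$, and $m=1$ when $p=1$. ∎

**Proof of Theorem C.** Suppose $\omega_p=\omega_{p+k}$ with $k\ge1$. Take $K_0$ from Proposition 3.2. By Proposition 4.3, Lemma 5.1 applies to $K_0$ with $U'=M$.

Let $\ell\to K_0$ be the line bundle of the double cover. Then $(f,df)$ is a nowhere vanishing section of $\ell\otimes(\mathbb R\oplus T^*M)$ over $K_0\times M$. The top Stiefel–Whitney class of this bundle therefore vanishes:
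$$\sum_{j=0}^{d}\lambda^{d+1-j}\times w_j(M)=0.$$
By the Künneth formula, each summand vanishes. If $w_j(M)\ne0$, then $\lambda^{d+1-j}=0$ on $K_0$, so $k+1\le d+1-j$. This is the first claim. Since $w_d(M)[M]=\chi(M)$ mod 2, it also covers odd Euler characteristic.

Finally, let $M$ be an oriented four-manifold, and suppose $\omega_p=\omega_{p+1}$. Zero is a regular value of each $f_{V,u}$. So the ambient isotopy class of $\Omega=\{f_{V,u}\ge0\}$ is locally constant on the connected space $\widetilde K_0$. Hence $\Omega$ is ambient isotopic to $\Omega'=\{f_{V,u}\le0\}$.

Any two cycles in the interior of $\Omega$ can thus be made disjoint in $M$, so the intersection form of $\Omega$ vanishes. The same holds for $\Omega'$. By Novikov additivity, $M$ has signature zero. ∎

## 6. Proof of Theorem D

**Lower bounds.** It is known that $\omega_1(\mathbb{RP}^3)=\pi^2$ and $\omega_1(\mathbb{RP}^7)=\pi^4/4$ [BL1, BL2, RL]. The Hopf map $\mathbb{RP}^7\to\mathbb{CP}^3$ is a Riemannian submersion with fibers of length $\pi$. Pulling back a sweepout multiplies its mass by $\pi$ (compare [CG]). So $\omega_1(\mathbb{CP}^3)\ge\pi^3/4$.

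By Theorem A, it remains to construct $(d+1)$-sweepouts with these maximal masses.

**A construction.** Let $X$ be a closed connected manifold, with a double cover $\widetilde X$ of class $w$ and associated line bundle $\ell$. Suppose $\xi\mapsto Q_\xi$ is a continuous odd map from $\widetilde X$ to the traceless symmetric orthogonal $2q\times2q$ matrices, where $q\geq 2$. For $s\in[-1,1]$ define, on $\mathbb{RP}^{2q-1}$,
$$u_{\xi,s}([x])=\operatorname{sign}\big(\langle Q_\xi x,x\rangle-s\big),\qquad|x|=1 .$$
The corresponding boundary is a Clifford hypersurface of area
$$2^{-q}\,|S^{q-1}|^2\,(1-s^2)^{(q-1)/2}.$$
The maximum is $\pi^2$ for $q=2$ and $\pi^4/4$ for $q=4$.

We have $u_{-\xi,-s}=-u_{\xi,s}$, and $u_{\xi,\pm1}=\mp1$ almost everywhere. So these boundaries define a map $\Phi$ from the Thom space of $\ell$ to $\mathcal Z$, continuous in the flat and varifold topologies. The class $\Phi^*\lambda$ is nonzero on a compactified fiber, so it is the Thom class $\Theta$. Since $\Theta^{k+1}=w^k\,\Theta$, the map $\Phi$ is a $(k+1)$-sweepout whenever $w^k\neq0$.

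The height of $w$ for the full space of such matrices is computed in [BBKV]. We use explicit subfamilies instead.

**The case $\mathbb{RP}^3$.** For unit imaginary quaternions $a,b$, put $Q(x)=axb$. This is a traceless symmetric orthogonal map of $\mathbb H$. Take $X=\mathbb{RP}^2\times\mathbb{RP}^2$. Then $w=\alpha+\beta$ is the sum of the two generators, and $w^3=\alpha^2\beta+\alpha\beta^2\ne0$, as in [AMN, Proposition 3.1]. Hence $\omega_4\le\pi^2$.

**The case $\mathbb{RP}^7$.** For orthonormal imaginary octonions $a,b,c$, the left multiplications $L_a,L_b,L_c$ are anticommuting skew orthogonal maps of $\mathbb R^8$. So $Q=L_aL_bL_c$ is symmetric and orthogonal. It is traceless because it anticommutes with $L_e$ for a unit imaginary $e\perp a,b,c$. It depends only on the oriented span of $a,b,c$, and changes sign with the orientation.

We may thus take $X$ to be the Grassmannian $G_3(\mathbb R^7)$, with $w=w_1$ of the tautological bundle. By Pieri's rule, the coefficient in $w_1^k$ of the Schubert class of a partition of $k$ is the number of standard Young tableaux of that shape, mod 2. The shape $(3,3,1)$ fits in a $3\times4$ box and has 21 tableaux. So $w_1^7\neq0$, and $\omega_8\le\pi^4/4$.

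**The case $\mathbb{CP}^3$.** In the previous family, fix $c$ and let $a,b$ vary in $c^\perp$. Each $Q$ commutes with the complex structure $L_c$. So the functions $u_{\xi,s}$ descend to $\mathbb{CP}^3$, and the areas are divided by $\pi$. Now $X=G_2(\mathbb R^6)$. The shape $(3,3)$ fits in a $2\times4$ box and has 5 tableaux. So $w_1^6\ne0$, and $\omega_7\le\pi^3/4$. ∎

**Remaining questions.** I do not know whether Theorem A holds for $d\ge8$, where singular points could sweep out $M$. Nor do I know whether Theorems B(2) and C hold for all metrics when $5\le d\le7$. It also remains open whether a metric on $S^3$ with $\omega_1=\omega_4$ must be surface Zoll.
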